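\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{xpl}{Example}

\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}

\begin{document}

\title{Commuting homeomorphisms, symplectic forms\\ and reversed orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By work of Handel and of Franks, Handel and Parwani, two commuting $C^1$ diffeomorphisms of the disc, or of a closed surface of genus at least two, have a common fixed point if they are isotopic to the identity. Whether this holds for homeomorphisms is an old question. We show that it does when the homeomorphisms preserve area. With no isotopy assumption, two commuting homeomorphisms of a closed surface of genus $g\geq 3$ which preserve area and orientation have a common orbit of at most $2g-2$ points. The proof applies Seiberg--Witten theory to both orientations of a surface bundle over the torus. It makes essential use of the invariant measure, and leaves the dissipative case open.
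\end{abstract}

Let $S$ be a compact connected oriented surface with $\chi(S)\neq 0$. Every homeomorphism of $S$ isotopic to the identity has a fixed point, and it is natural to ask whether two such homeomorphisms must share one when they commute. On the sphere they need not, as half-turns about perpendicular axes show. Apart from this phenomenon, the answer is positive under a variety of regularity assumptions. Lima \cite{lima} treated commuting flows, and Bonatti \cite{bon1,bon2} treated diffeomorphisms $C^1$--close to the identity. Handel \cite{handel} dealt with pairs of $C^1$ diffeomorphisms of the sphere, and Franks, Handel and Parwani \cite{fhp1,fhp2} with abelian groups of $C^1$ diffeomorphisms of the plane, the sphere and surfaces of higher genus. B\'eguin, Le Calvez, Firmo and Miernowski \cite{blfm} obtained further fixed points in the presence of an invariant measure. For homeomorphisms, the available results need extra hypotheses, such as finiteness of the fixed sets \cite{handel}. As far as we know, the question has remained open even for two area-preserving homeomorphisms of the disc. Here we answer it for area-preserving homeomorphisms of every surface.

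Our starting point is LeBrun's use \cite{lebrun} of the fact that a surface bundle is symplectic for \emph{both} of its orientations, so that Seiberg--Witten theory can be applied to it twice. For a bundle over the torus, the two applications produce pseudo-holomorphic curves whose areas, measured by one fixed closed form, are negatives of each other. One of these areas is therefore non-positive, and we never need to compute it.

Let $\Sigma$ be a closed connected oriented surface of genus $g\neq 1$. Let $T=\RR^2/\ZZ^2$, with coordinates $(s,t)$ and area form $\tau=ds\wedge dt$, and let $\pi\colon E\to T$ be a smooth oriented $\Sigma$--bundle. Write $F$ for a fiber, $V=\ker d\pi$ for the vertical bundle, and $e$ for the Euler class of $V$. Suppose that $\beta$ is a closed $2$--form on $E$ which is positive on $V$. Its orthogonal complement $H=V^{\perp\beta}$ is a connection, and
$$\beta=\beta^V+R\,\pi^*\tau ,$$
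where $\beta^V$ has kernel $H$ and $R$ is a function on $E$. We call $\beta$ \emph{flat} where $R=0$. For $L>\max|R|$, the forms
$$\omega_\pm=\beta\pm L\,\pi^*\tau$$
are symplectic; cf.\ \cite{thurston,lebrun}. The first induces the given orientation of $E$, and the second the opposite one.

Choose any positively oriented complex structures $i$ on $T$ and $j$ on $V$. Then $J_\pm=j\oplus(\pm i)$ is an $\omega_\pm$--compatible almost-complex structure on $V\oplus H$. Since the tangent bundle of $T$ is trivial, the canonical class is $K=-e$ for either sign.

By a \emph{$J_\pm$--curve} we mean a $J_\pm$--holomorphic map from a closed, possibly disconnected, Riemann surface $C$ to $E$ which is non-constant on each component. Repeated components are allowed, and we suppress the map from the notation. Each component either covers a fiber or is a branched cover of $(T,\pm i)$, so $C$ has a degree $k\geq 0$ over $T$. The projection $TC\to V$ is complex-linear, and hence
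\begin{equation}\label{pos}
\beta^V|_C\geq 0 .
\end{equation}
We call the integral of $\beta^V$ over a part of $C$ its \emph{energy}.

\begin{lem}
Define $A\in H^2(E;\ZZ)$ and $k=A(F)$ in one of the following ways:
\begin{enumerate}
\item[\rm(i)] $A=-e$ and $k=2g-2$, if $g\geq 3$;
\item[\rm(ii)] $A=-2e$ and $k=4$, if $g=2$;
\item[\rm(iii)] $A=e$ and $k=2$, if $g=0$;
\item[\rm(iv)] $A$ is the pull-back of the positive generator of $H^2(\Sigma;\ZZ)$ and $k=1$, if $E=\Sigma\times T$ is the trivial bundle.
\end{enumerate}
Then, for each sign and all $i$ and $j$, there is a $J_\pm$--curve $C_\pm$ of degree $k$ with
\begin{equation}\label{sign}
\int_{C_\pm}\beta=\pm\langle A\cup[\beta],[E]\rangle .
\end{equation}
\end{lem}

\begin{proof}
Fix a sign, and orient $E$ by $\omega_\pm$. It suffices to find a $J_\pm$--curve Poincar\'e dual to $A$ for this orientation.

The Euler characteristic of $E$ vanishes. So does its signature, by \cite{meyer} if $g\geq 2$, and trivially if $g=0$. Thus $e^2=0$ and $b^+=b_1-1\geq 1$. For a class $B$ which is a rational multiple of $e$, let $SW(B)$ be the Seiberg--Witten invariant of the canonical spin$^c$ structure twisted by $B$, taken in Taubes's chamber if $b^+=1$. The moduli space has dimension $B\cdot(B-K)=0$. We use two theorems of Taubes \cite{t1,t2}: that $SW(0)=\pm1$, and that if $SW(B)\neq0$ then $B$ is dual to a pseudo-holomorphic curve for every compatible almost-complex structure.

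If $b^+>1$, then $g\geq 2$, and charge conjugation gives $SW(K)=\pm SW(0)\neq 0$. This proves (i), and two copies of the resulting curve prove (ii). In case (iv) we have $K=(2g-2)A$. The basic classes of $\Sigma\times T$ are the classes $2mA-K$ with $0\leq m\leq 2g-2$, with invariants $\pm\binom{2g-2}{m}$; see \cite{fm}. Hence $SW(A)\neq0$.

If $b^+=1$, then $H^1(E;\ZZ)=\pi^*H^1(T;\ZZ)$. The wall-crossing formula \cite{liliu} says that the invariants in the two chambers differ, up to sign, by half the value on $F$ of the first Chern class $2A-K$. Charge conjugation exchanges the chambers, so
$$SW(A)=\pm SW(K-A)\pm(k+1-g).$$
In case (i) this is $\pm1\pm(g-1)\neq0$. In the other cases, where $g=0$ in (iv), we have $(K-A)(F)<0$. No curve has negative degree, so $SW(K-A)=0$, and $SW(A)=\pm(k+1-g)\neq0$.
\end{proof}

\begin{xpl}
Let $f_1,f_2$ be commuting diffeomorphisms of $\Sigma$ which preserve an area form $\sigma$, and let $E=(\Sigma\times\RR^2)/\ZZ^2$ be their suspension. Then $\sigma$ descends to a flat form $\beta$. By \eqref{pos}, both numbers in \eqref{sign} are non-negative, so both vanish. The curves $C_\pm$ therefore have zero energy, and are unions of horizontal leaves. Thus $f_1$ and $f_2$ have a common orbit of at most $k$ points.

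In case (iv), with $g\geq2$, the vanishing of \eqref{sign} amounts to the theorem of Kawasaki, Kimura, Matsushita and Mimura \cite{kkmm} that the fluxes of $f_1$ and $f_2$ have zero cup product. The idea of extracting periodic orbits from Seiberg--Witten theory is of course familiar for a single map; cf.\ \cite{ht}.
\end{xpl}

Our aim is to make this argument survive the loss of all differentiability.

\begin{defn}
A \emph{conservative pair} on a compact oriented surface $S$ is a pair $(f_1,f_2)$ of commuting orientation-preserving homeomorphisms which preserve a Borel probability measure with full support and no atoms. Its \emph{suspension} is the topological bundle $(S\times\RR^2)/\ZZ^2\to T$.
\end{defn}

\begin{thm}\label{one}
Let $S$ be the closed disc, or a compact connected oriented surface with $\chi(S)<0$. If $(f_1,f_2)$ is a conservative pair on $S$, and both maps are isotopic to the identity, then $f_1$ and $f_2$ have a common fixed point.
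\end{thm}

On the disc the isotopy assumption is automatic. We will deduce Theorem \ref{one} from a statement which covers every isotopy class.

\begin{thm}\label{two}
Let $(f_1,f_2)$ be a conservative pair on a closed connected oriented surface $\Sigma$ of genus $g\neq1$. Then some non-empty set of at most $k$ points is invariant under both maps, where $k=2g-2$ if $g\geq3$, $k=4$ if $g=2$, and $k=2$ if $g=0$. One may take $k=1$ if $g\geq 2$ and both maps are isotopic to the identity, or if $g=0$ and the suspension is trivial.
\end{thm}

One can smooth $f_1$ and $f_2$, but the smoothings no longer commute, and a $C^0$--small commutator may require a great deal of curvature. We will keep the curves from profiting by this curvature by adapting the displacement trick which Seyfaddini \cite{sey} used to prove the $C^0$--continuity of the spectral norm.

\begin{proof}
By the Oxtoby--Ulam theorem \cite{ou,fathi}, we may assume that the invariant measure is given by a smooth area form $\sigma$ of total area $1$. Fix a complex structure $j_0$ on $\Sigma$, and measure lengths with the metric $\sigma(\cdot,j_0\cdot)$. Let $k$ be as in the statement. For each small $\varepsilon>0$ we will find $k$ points which are nearly permuted by both maps.

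\medskip\noindent\emph{Step 1.}
We first claim that $f_1,f_2$ are uniform limits of area-preserving diffeomorphisms $a_1,a_2$ whose commutator $c$ is Hamiltonian. Area-preserving smooth approximations exist by \cite{oh,sik}, and if $g=0$ there is nothing more to prove.

If $g\geq2$, we use Fathi's mass flow \cite{fathi}. This is a continuous homomorphism to $H_1(\Sigma;\RR)$, defined on the identity component of the group of area-preserving homeomorphisms. That component is open, and the kernel of the mass flow is normal in the whole group. On diffeomorphisms the mass flow is dual to the flux, so the diffeomorphisms in its kernel are the Hamiltonian ones \cite{ban}. The mass flow of $a_\nu f_\nu^{-1}$ is small, for $\nu=1,2$, and we make it vanish by composing $a_\nu$ with the time-one map of a small symplectic vector field. Then $a_\nu\equiv f_\nu$ modulo the kernel. Since $f_1$ and $f_2$ commute, $c$ lies in the kernel, as claimed.

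Note that $c\to\mathrm{id}$ uniformly as $a_\nu\to f_\nu$. We now apply the $C^0$ fragmentation theorem for surfaces \cite{epp,sey}. It provides an integer $N$ and a finite list of closed discs in $\Sigma$, such that every Hamiltonian diffeomorphism $c$ sufficiently $C^0$--close to the identity factors as
$$c=c_1\cdots c_N ,$$
where each $c_m$ is an area-preserving diffeomorphism supported in one of the discs, and $c_m\to\mathrm{id}$ uniformly as $c\to\mathrm{id}$. After enlarging the discs slightly, each $c_m$ is generated by a time-dependent Hamiltonian supported in its disc.

\medskip\noindent\emph{Step 2.}
For each disc $D$ in the list, fix a Morse function $h$ on $\Sigma$ with no critical point in $D$. Let $\psi$ be the time-$\varepsilon$ map of its Hamiltonian flow. The periods of the non-constant orbits of this flow have a positive lower bound \cite{yorke}. So if $\varepsilon$ is small, the only points of period at most $k$ for $\psi$ are the critical points of $h$. Fix such an $\varepsilon$.

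The same is then true of $c'\psi$, whenever $c'$ is supported in $D$ and is sufficiently $C^0$--close to the identity. Indeed, choose an open neighborhood $W$ of the critical set such that $\psi^n(W)\cap D=\emptyset$ for $0\leq n\leq k$. For $1\leq n\leq k$, we have $(c'\psi)^n=\psi^n$ on $W$. On the compact set $\Sigma\setminus W$, the map $\psi^n$ moves every point by a definite amount, and $(c'\psi)^n$ is uniformly close to $\psi^n$.

Now choose $a_\nu$ within $\varepsilon$ of $f_\nu$, and so close to $f_\nu$ that this applies to every $c_m$. If $\psi_m$ is the map attached to the disc supporting $c_m$, then
\begin{equation}\label{fact}
c=(c_1\psi_1)\,\psi_1^{-1}\cdots(c_N\psi_N)\,\psi_N^{-1}.
\end{equation}
Fix a smooth function $b\geq0$ on $\RR/\ZZ$, supported in $(0,\frac12)$, with integral $1$. We generate $c_m\psi_m$ by running first the flow of $h$ and then the isotopy of $c_m$. Each of the $2N$ factors $\varphi$ in \eqref{fact} is thus the time-one map of a smooth Hamiltonian $G_\theta$, $\theta\in\RR/\ZZ$, with the following properties. Here $D$ is a disc from the list, and $h$ is its Morse function or the negative of it.
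\begin{enumerate}
\item[(a)] $G_\theta=\varepsilon\, b(\theta)\,h$ outside $D$.
\item[(b)] Every point of period at most $k$ for $\varphi$ is a critical point of $h$.
\end{enumerate}
We have no control over the size of $G_\theta$ inside $D$.

\medskip\noindent\emph{Step 3.}
Consider the two bands
$$B_1=(\RR/\ZZ)\times[\tfrac14,\tfrac34],\qquad B_2=[\tfrac14,\tfrac34]\times(\RR/\ZZ)$$
in $T$. Their complement is an open square, in which we choose $2N$ disjoint closed discs, one for each factor in \eqref{fact}. That relation defines a flat $\Sigma$--bundle over the complement of the interiors of these discs. Its holonomy along $B_\nu$ is $a_\nu$, and its holonomies around the discs are the factors $\varphi$. The form $\sigma$ descends to a flat form $\beta$ on it.

We fill in each disc $\Delta$ by $\Delta\times\Sigma$. In polar coordinates $(r,\theta)$, with $\theta\in\RR/\ZZ$, set
\begin{equation}\label{cap}
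\beta=\sigma+d\bigl(\rho(r)\,G_\theta\,d\theta\bigr).
\end{equation}
Here $\rho$ is non-decreasing, vanishes near $r=0$, and equals $1$ on a collar of $\partial\Delta$. Then
\begin{equation}\label{vert}
\beta^V=\sigma+\rho\,d_\Sigma G_\theta\wedge d\theta ,\qquad
R\,\pi^*\tau=\rho'\,G_\theta\,dr\wedge d\theta .
\end{equation}
Over the collar, $\beta$ is flat. The connection is spanned there by $\partial_r$ and $\partial_\theta+X_\theta$, where $X_\theta$ is the Hamiltonian vector field of $G_\theta$; this fixes our sign convention. The holonomy is therefore $\varphi$, and the pieces glue to a smooth bundle $E\to T$ with a closed form $\beta$ as above.

In the cases where we claim $k=1$, this bundle is trivial, provided that the $a_\nu$ are close enough to the $f_\nu$. For $g\geq2$, its monodromy lies in the identity component of the diffeomorphism group, which is contractible \cite{ee}.

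For $g=0$, oriented bundles over $T$, whether smooth or topological, are classified by $\pi_1\mathrm{Homeo}_+(S^2)=\pi_1SO(3)$. The commutator of paths from the identity to $f_1$ and $f_2$ is a loop representing the suspension. Prolong these paths by short paths to $a_1$ and $a_2$. Their commutator is then homotopic to the same loop followed by a short path to $c$. Closing this up with the product of the Hamiltonian paths of the factors in \eqref{fact} gives the class of $E$. The paths for $\psi_m$ and $\psi_m^{-1}$ cancel. The path for $c_m$ lies in the contractible group of homeomorphisms supported in a disc, so it is homotopic to the Alexander isotopy, which is short. Since $\mathrm{Homeo}_+(S^2)$ is locally contractible, $E$ has the same class as the suspension.

In all cases, then, the Lemma supplies a class $A$ with $A(F)=k$. We know nothing about the number $\langle A\cup[\beta],[E]\rangle$. \emph{We choose the orientation for which the right-hand side of \eqref{sign} is non-positive.} For any $i$ and $j$, we obtain a curve $C$ of degree $k$ with
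\begin{equation}\label{neg}
\int_C\beta\leq0 .
\end{equation}
Components lying in fibers have positive $\beta$--area, so we may discard them. Thus $C\to T$ is a $k$--sheeted branched cover. By \eqref{neg}, its total energy is at most
$$\Lambda=k\int_T\Bigl(\max_{\text{fiber}}|R|\Bigr)\,\tau .$$
This number may be large, but it does not depend on $i$ or $j$.

\medskip\noindent\emph{Step 4.}
We next specify $i$ and $j$. On the bands, let $i$ be standard. On each collar, reparametrize $r$ by a coordinate $x\in[0,\ell]$, and let $i$ be the standard structure of the cylinder $[0,\ell]\times\RR/\ZZ$. The length $\ell$ will be very large. Over each disc $\Delta$, put $j=j_0$.

Cut $B_1\cup B_2$ along $s=0$ and $t=0$. This gives a cross in $[0,1]^2$, over which we trivialize $E$ by the flat connection. The point $y$ over $(1,t)$ is identified with $a_1(y)$ over $(0,t)$, and similarly for $a_2$. Put $j=j_0$ over the cross, except in the strips $s\geq1-w$ and $t\geq1-w$. In these strips, run through fixed paths of complex structures from $j_0$ to $a_1^*j_0$ and to $a_2^*j_0$, constant near their ends. The lengths defined by the resulting metrics $\sigma(\cdot,j\cdot)$ are comparable to the original ones by a factor $M$ which does not depend on $w$. Choose $w<\frac14$ so that $M\sqrt w\leq1$. Extend $i$ and $j$ arbitrarily over the rest of $T$ and $E$.

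On a collar, the energy density of a local sheet $y(x,\theta)$ of $C$ is $|\partial_\theta y-X_\theta(y)|^2$. So each collar contains a circle $x=\text{const}$, free of branch values, over which $C$ consists of loops $y\colon\RR/n\ZZ\to\Sigma$ with $n\leq k$ and
$$\int|\partial_\theta y-X_\theta(y)|^2\,d\theta\leq 2\Lambda/\ell .$$
As $\ell\to\infty$, any sequence of such loops has a subsequence converging uniformly to a closed orbit of $X_\theta$ of integer period at most $k$. By (a) and (b), this orbit is constant, at a critical point of $h$. It follows that $X_\theta(y)\to0$ uniformly, and so the lengths of the loops tend to zero. We may therefore fix $\ell$ so large that, over each chosen circle,
\begin{equation}\label{loops}
\text{the loops avoid $D$ and have total length at most $\varepsilon$.}
\end{equation}

\medskip\noindent\emph{Step 5.}
Let $\Delta'\subset\Delta$ be the disc bounded by one of these circles, and let $C'$ be the part of $C$ over it. We claim that
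\begin{equation}\label{capbound}
\int_{C'}\beta\geq-\kappa\,\varepsilon ,
\end{equation}
where $\kappa$ depends only on $k$ and on the fixed discs and Morse functions.

Take a small disc around a maximum point of $h$, disjoint from $D$ and bounded by a level curve of $h$. Choose a smooth function $q\geq0$ supported in its interior, which is a function of $h$ there and satisfies $\int_\Sigma q\sigma=1$. Let $Q$ be the function supported in the same disc with $dQ=q\,dh$. Let $\lambda$ be a $1$--form on $\Sigma$ with $d\lambda=\sigma-q\sigma$. These choices depend only on $D$ and $h$. On $\Delta\times\Sigma$, consider the closed form
$$\beta'=q\sigma+d\bigl(\varepsilon\,\rho(r)\,b(\theta)\,Q\,d\theta\bigr).$$
On the support of $q$ we have $G_\theta=\varepsilon bh$, by (a). Hence \eqref{vert} gives
$$\beta'=q\,\beta^V+\varepsilon\,\rho'\,b\,Q\,dr\wedge d\theta .$$
Using \eqref{pos}, we obtain
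$$\int_{C'}\beta'\geq-k\varepsilon\max|Q| .$$
On the other hand, \eqref{cap} shows that
$$\beta-\beta'=d\bigl(\lambda+\rho\,(G_\theta-\varepsilon bQ)\,d\theta\bigr).$$
The boundary of $C'$ avoids $D$, so $G_\theta=\varepsilon bh$ along it. Stokes's theorem and \eqref{loops} now yield
$$\Bigl|\int_{C'}(\beta-\beta')\Bigr|\leq\varepsilon\max|\lambda|+k\varepsilon\bigl(\max|h|+\max|Q|\bigr).$$
This proves \eqref{capbound}.

\medskip\noindent\emph{Step 6.}
Outside the $2N$ discs $\Delta'$, the form $\beta$ is flat. By \eqref{neg} and \eqref{capbound}, the energy of $C$ over this region is at most
$$\eta=2N\kappa\,\varepsilon .$$
In particular, this bounds the energy over each band.

Over $B_1$, the energy density of a sheet is the squared norm of $\partial_sy$ in the metric $\sigma(\cdot,j\cdot)$. By Fubini's theorem there is a circle $t=t_0$ in $B_1$, free of branch values, along which the integrals of these densities over all $k$ sheets add up to at most $4\eta$. Choose a circle $s=s_0$ in $B_2$ in the same way. Let $Y\subset\Sigma$ be the non-empty set of at most $k$ points of $C$ over $(s_0,t_0)$.

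Start at $y\in Y$, and follow a sheet once around the circle $t=t_0$. In our trivialization, it runs from $y$ to some point $z$ over $s=1$, and then from $a_1(z)$ over $s=0$ to some $y'\in Y$. By the Cauchy--Schwarz inequality, each of these two paths has length at most
$$2\sqrt\eta\,(1+M\sqrt w)\leq4\sqrt\eta$$
in the fixed metric. If $\mu$ is a modulus of continuity for $f_1$ and $f_2$, it follows that
$$\operatorname{dist}\bigl(f_1(y),Y\bigr)\leq\mu(4\sqrt\eta)+\varepsilon+4\sqrt\eta .$$
The circle $s=s_0$ gives the same bound for $f_2$.

Neither $N$ nor $\kappa$ depends on $\varepsilon$, so this bound tends to zero with $\varepsilon$. Along a subsequence, the sets $Y$ converge to a non-empty set of at most $k$ points which each $f_\nu$ maps into itself. Being finite, this set is invariant.
\end{proof}

Theorem \ref{one} now follows. If $S$ is closed, it is a special case of Theorem \ref{two}. Otherwise, doubling the surface, the maps and the measure gives a conservative pair on a closed surface. If $\chi(S)<0$, the double has genus at least two, and the doubled maps are isotopic to the identity. If $S$ is the disc, its suspension is classified by the Euler number of the boundary circle bundle. This number vanishes, because commuting orientation-preserving homeomorphisms of the circle have commuting lifts to $\RR$. The doubled suspension is therefore a trivial sphere bundle. In either case Theorem \ref{two} gives a common fixed point in the double, and hence in $S$.

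The bound in Theorem \ref{two} is attained in genus $0$ by two half-turns. It is attained in genus $3$ by the diagonal action of $\ZZ_4\times\ZZ_4$ on the Fermat quartic, whose smallest orbits have four points. Translations of the torus show that genus $1$ must be excluded. Our argument does not extend to three or more commuting homeomorphisms, and we do not know whether the invariant measure can be dispensed with.

\end{document}
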